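\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\ind}{\mathbf 1}

\title{Fleming-Viot selects with a cutoff:\\ The finite-size correction for general walks.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}
Let $N$ particles follow independent copies of an absorbed random walk, each absorbed particle being restarted from the position of another one. We study how fast the stationary absorption rate $\lambda_N$ of this Fleming-Viot system approaches the rate $\lambda$ of the minimal quasi-stationary distributions. The walk is any uniformly elliptic walk on a graph of bounded degree that is absorbed from a finite set in a time with an exponential tail. We assume no homogeneity, reversibility, monotonicity or spectral gap. We prove that, up to replacing $N$ by a power of $N$, the rate $\lambda_N$ is the branching rate at which one individual founds an immortal family with probability $1/N$. Up to a polynomially small error, it is also the principal eigenvalue of the walk killed where its ground state exceeds $N$. The power is $1+o(1)$ for a class that contains all asymptotically homogeneous walks on the half-line. This is a rigorous and general form of the cutoff rule of Brunet and Derrida. In examples, $\lambda_N-\lambda$ is a power of $N$, a power of $\log N$ or, in a random medium, of order $(\log\log N)^{-2}$.

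\vskip 3mm
\noindent{\it AMS 2020 subject classifications.} Primary 60K35; Secondary 60J27, 60J80.

\noindent{\it Key words and phrases.} Quasi-stationary distributions, Fleming-Viot processes, selection principle, cutoff approximation, pulled and pushed fronts.

\section{Introduction}

An absorbed Markov chain often has a continuum of \emph{quasi-stationary distributions}, that is, of laws preserved by the evolution conditioned on survival. Those with the largest absorption rate are called \emph{minimal}. In 1978, Cavender \cite{cavender} found that for birth and death chains the minimal one is recovered by truncating the chain at a level $L$ and letting $L$ grow.

In 1996, Burdzy, Holyst, Ingerman and March \cite{BHIM} proposed to imitate the conditioned evolution with $N$ particles. In their \emph{Fleming-Viot} system the particles move independently, and an absorbed particle restarts at once from the position of one of the other $N-1$, chosen uniformly. In 2012, Asselah, Ferrari, Groisman and Jonckheere \cite{AFGJ} proved that for subcritical Galton-Watson processes the stationary system selects the minimal distribution as $N\to\infty$. They asked about the random walk with a drift towards the origin, and about bounds of order $1/N$ in equilibrium. Selection was then obtained under Lyapunov conditions by Villemonais \cite{V15} and by Champagnat and Villemonais \cite{CV}, and for Brownian motion with drift by Tough \cite{tough}. For the walk with drift, Asselah and Thai \cite{AT} proved ergodicity and Mari\'c \cite{maric} gave numerical evidence. A bias of order $1/N$ is known under uniform mixing \cite{rousset}. None of these works identifies the size of the error when it is larger than $1/N$.

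In 1997, Brunet and Derrida \cite{BD97} suggested both a reason for selection and a way to compute the error: a front made of $N$ particles should behave like the limiting equation with a \emph{cutoff} where the density is $1/N$. In 2026 they used this approximation to predict the flux of absorbed particles in Fleming-Viot systems on the half-line \cite{BD26}. In other words, a finite population should act as one of Cavender's truncations. We prove this for general walks, and we locate the truncation.

Let $\Lambda$ be an infinite connected graph of bounded degree with a root $o$. The \emph{driving walk} $X_t$ jumps from $x$ to $y$ at rate $q(x,y)$ and is absorbed at rate $\kappa(x)$. Its generator is
\[
Qf(x)=\sum_y q(x,y)\big(f(y)-f(x)\big)-\kappa(x)f(x),
\]
with semigroup $P_t$ and kernel $p_t(x,y)$. For finite connected $D$, let $-\lambda(D)$ be the Perron eigenvalue of the restriction of $Q$ to $D$, and let $\varphi_D$ be a positive eigenvector, extended by $0$. Put $\lambda=\inf_D\lambda(D)$. Our standing assumption is the following.

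\medskip
\noindent{\bf (H)} \emph{The rates $q(x,y)$ are bounded above and away from zero on pairs of neighbors, and vanish on other pairs. The support of $\kappa$ is finite, absorption is certain, and $\lambda>0$.}
\medskip

Then $\lambda$ is the absorption rate of the minimal quasi-stationary distributions. We fix a \emph{ground state} $h$: a pointwise limit of $\varphi_D/\varphi_D(o)$ along a sequence of growing balls, rescaled so that $\inf h=1$ (Lemma \ref{lem-h}). It solves $Qh=-\lambda h$. We set
\[
D_n=\{x: h(x)\le n\}.
\]
For a configuration $\xi\in\Lambda^N$ write $m(f)=\frac1N\sum_i f(\xi(i))$. When the Fleming-Viot system is ergodic, with invariant measure $\Pi_N$, its \emph{flux} is
\begin{equation}\label{flux}
\lambda_N=\iota_N\int m(\kappa)\,d\Pi_N,\qquad \iota_N=-N\log(1-1/N)=1+O(1/N).
\end{equation}
Apart from the factor $\iota_N$, this is the number of absorptions per particle and per unit time. For any minimal quasi-stationary distribution $\nu$, the bias $\int m(\kappa)d\Pi_N-\nu(\kappa)$ equals $\lambda_N-\lambda+O(1/N)$.

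We compare Fleming-Viot with a system without interaction. Let individuals move as the driving walk, die when absorbed, and split in two at rate $b$. Let $u_b(x)$ be the probability that the family of one individual at $x$ never dies out, and define
\[
\ve(n)=\inf\{b>\lambda:\ u_b(o)\ge 1/n\}-\lambda .
\]
This tends to $0$ as $n\to\infty$ (Lemma \ref{lem-u}).

Our bounds are sharpest in two situations. The walk is \emph{gapped} if the hitting time $\tau_F$ of some finite set $F$ containing the support of $\kappa$ satisfies $E_xe^{b\tau_F}<\infty$ for some $b>\lambda$ and all $x$. Let $\hat p_t(x,y)=e^{\lambda t}p_t(x,y)h(y)/h(x)$. The walk is \emph{critical at infinity} if for each $\eta\in(0,1)$ there is $t>0$ such that, for all but finitely many $x$, some $y$ satisfies
\begin{equation}\label{crit}
\min\{\hat p_t(x,y),\hat p_t(y,x)\}\ \ge\ 2\big(h(y)/h(x)\big)^{\eta}.
\end{equation}
This says that the $h$-transformed walk can go down and up the levels of $\log h$ at a subexponential cost. We call the walk \emph{regular} if it is gapped or critical at infinity.

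\begin{theorem}\label{theo-main}
Assume {\rm (H)}. For large $N$ the Fleming-Viot system is ergodic. There are constants $a,c>0$ and $\chi>1$ such that, for all large $N$,
\begin{equation}\label{main-1}
(1-N^{-a})\,\ve(N^{\chi})\ \le\ \lambda_N-\lambda\ \le\ \ve(cN),
\end{equation}
\begin{equation}\label{main-2}
(1-N^{-a})\big(\lambda(D_{N^\chi})-\lambda\big)\ \le\ \lambda_N-\lambda\ \le\ \lambda(D_{N^{1/\chi}})-\lambda+N^{-a}.
\end{equation}
If the walk is regular, every $\chi>1$ is allowed, with $a$ depending on $\chi$.
\end{theorem}

The set $D_n$ lies between two balls with radii of order $\log n$. So, for every walk satisfying (H), \eqref{main-2} places $\lambda_N$ between the eigenvalues of two balls with radii of order $\log N$. For regular walks the cutoff sits where the ground state equals $N^{1+o(1)}$. Regularity is automatic in the classical setting.

\begin{proposition}\label{prop-line}
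Let a walk on $\N=\{1,2,\dots\}$ satisfy {\rm (H)} and have bounded jumps. Assume $q(x,x+z)\to q_\infty(z)$ as $x\to\infty$, with $q_\infty(\pm1)>0$ and $\sum_z zq_\infty(z)<0$. Let $\gamma$ minimize $\Psi(\theta)=\sum_z q_\infty(z)(e^{\theta z}-1)$. If $\lambda<-\Psi(\gamma)$, the walk is gapped. Otherwise $\lambda=-\Psi(\gamma)$, the walk is critical at infinity, and $\log h(x)\sim\gamma x$.
\end{proposition}

Finite-size corrections are thus reduced to one-particle computations. Here are four of them.

\begin{theorem}\label{theo-ex}
In {\rm (a)--(c)} the walk on $\N$ steps up at rate $q_+$ and steps down from $x$ at rate $d_x$, the step from $1$ being absorption. Fix $q_->q_+>0$, and put $w=\sqrt{q_+q_-}$ and $\gamma=\frac12\log(q_-/q_+)$.

\smallskip\noindent
{\rm (a)} Let $d_x=q_-$ for $x\ge2$, let $d_1>0$, and put $\omega=(1-d_1/q_-)e^\gamma$. Then
\[
\lambda_N-\lambda=\begin{cases}
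(1+o(1))\,\pi^2w\gamma^2/\log^2N,&\omega<1,\\
(1+o(1))\,\pi^2w\gamma^2/(4\log^2N),&\omega=1,\\
N^{-\min\{1,\,2k/(\gamma-k)\}+o(1)},&\omega=e^k>1.
\end{cases}
\]
{\rm (b)} Let $d_x=q_-+v(x)$, where $v>0$ decreases to $0$ and is regularly varying with index in $(-2,0]$. Then $\lambda_N-\lambda\sim(1-e^{-\gamma})\,v(\gamma^{-1}\log N)$.

\smallskip\noindent
{\rm (c)} Let the $d_x$ be independent, equal to $q_-$ with probability $p\in(0,1)$ and to a fixed $q'>q_-$ otherwise. Then, almost surely,
\[
\lambda_N-\lambda\ \sim\ \pi^2w\,(\log p)^2/(\log\log N)^2 .
\]
{\rm (d)} On $\Z^d$, let $\mu>0$ and let $W$ be the Green function $(\mu-\Delta)^{-1}\ind_{\{o\}}$ of the discrete Laplacian. Take $q(x,y)=W(y)/W(x)$ for neighbors and $\kappa=\ind_{\{o\}}/W(o)$. Let $U$ be the unit ball of the norm $x\mapsto\lim_{r\to\infty}-r^{-1}\log W(\lfloor rx\rfloor)$. Then $\lambda_N-\lambda\sim\Lambda_1(U)/\log^2N$, where $\Lambda_1(U)$ is the first eigenvalue of the Dirichlet Laplacian on $U$.
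\end{theorem}

In (a), the bias of the empirical measure at site $1$ is much larger than $1/N$ whenever $\omega<e^{\gamma/3}$. This includes the walk with constant drift, for which $\omega=0$. When $\omega>1$, a cutoff placed where the quasi-stationary \emph{density} is $1/N$ would give the exponent $2k/(\gamma+k)$, which is not the correct one.

The proof of Theorem \ref{theo-main} has two main steps. The first compares the flux with a branching rate. Write $S_f=\sum_if(\xi(i))=Nm(f)$.

\begin{proposition}\label{prop-branching}
There are $c,C>0$ such that, for large $N$ and all $b\in(\lambda,\lambda+1]$:
\begin{enumerate}
\item[\rm (i)] if $Nu_b(o)\ge C$, then $\lambda_N\le b$;
\item[\rm (ii)] $\lambda_N\ge b-b\,\Pi_N(S_{u_b}>c)$.
\end{enumerate}
\end{proposition}

The second step bounds the particles that are far away. The probability below is small \emph{compared with the correction itself}, which allows one argument to cover logarithmic and polynomial corrections.

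\begin{proposition}\label{prop-rightmost}
For large $N$ the system is ergodic, and $\lambda_N-\lambda\ge c/N$. There are $\alpha,a>0$ such that, for large $N$,
\begin{equation}\label{tail}
\Pi_N\big(m(h)\ge N^\alpha\big)\ \le\ N^{-a}(\lambda_N-\lambda).
\end{equation}
If the walk is regular, every $\alpha>0$ is allowed, with $a$ depending on $\alpha$.
\end{proposition}

Several ideas used here come from the study of fronts. The link between the speed of $N$ particles and a survival probability of order $1/N$ was explored by Derrida and Simon \cite{DS}. It underlies the proof by B\'erard and Gou\'er\'e \cite{BG} of the $(\log N)^{-2}$ correction for a branching random walk with selection. Mueller, Mytnik and Quastel \cite{MMQ} treated the noisy Fisher-KPP equation. Those proofs use translation invariance and monotonicity, and we have neither. Hallatschek \cite{hall} observed that sampling noise can be balanced against the quadratic term of a survival equation, and Proposition \ref{prop-branching} rests on such a balance. The weight $1-1/N$ behind \eqref{flux} is that of Villemonais \cite{V14}, and Tough \cite{tough} used it to get $\lambda_N\ge\lambda$. The density cutoff for pushed fronts is discussed by Kessler, Ner and Sander \cite{KNS}. The range $0<k<\gamma/3$ in (a) corresponds to the semi-pushed waves found by Birzu, Hallatschek and Korolev \cite{BHK}, which Tourniaire \cite{tourniaire} studied in a branching model without interaction.

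Three questions remain open here. We do not know whether $\chi$ can be taken close to $1$ without regularity. Our results concern the flux, and give no upper bound on the error for the whole empirical measure. Finally, (H) excludes infinite absorbing boundaries and unbounded rates, and so it excludes Galton-Watson processes.

The next section derives Theorem \ref{theo-main} from these propositions and two further estimates.

\section{Notation and Strategy}\label{sec-strategy}

Let $K$ be a finite connected set containing $o$ and the support of $\kappa$, and let $\bar q=\sup_x\big(\kappa(x)+\sum_yq(x,y)\big)$. The Fleming-Viot generator is denoted by $\cL$. The constants $c,C>0$ may change from line to line. They never depend on $N$, and we say so when they must be uniform in another parameter.

The first further estimate limits the growth of the survival probability in space.

\begin{proposition}\label{prop-growth}
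There are $\zeta\ge1$, $b_0>\lambda$ and $C$ such that
\begin{equation}\label{growth}
u_b(x)\le C\,u_b(o)\,h(x)^\zeta\qquad\text{for all }x\in\Lambda,\ b\in(\lambda,b_0].
\end{equation}
If the walk is regular, every $\zeta>1$ is allowed, with $b_0$ and $C$ depending on $\zeta$.
\end{proposition}

The second is the analogue of Proposition \ref{prop-branching}(ii) for the truncated walk.

\begin{proposition}\label{prop-box}
For large $N$ and $n$,
\[
\lambda_N\ \ge\ \lambda(D_n)-C\,(\log n)\,\Pi_N\big(m(h)\ge cn/N\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{theo-main}]
Take $\alpha,a$ from Proposition \ref{prop-rightmost} and $\zeta$ from Proposition \ref{prop-growth}, and fix $\chi>\zeta(1+\alpha)$. For a regular walk, any $\chi>1$ can be reached in this way. We decrease $a$ when needed.

\noindent\emph{Upper bound in \eqref{main-1}.} Take $c=1/C$, with $C$ from Proposition \ref{prop-branching}(i). Every $b>\lambda+\ve(cN)$ satisfies $Nu_b(o)\ge C$, and so $\lambda_N\le\lambda+\ve(cN)$.

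\noindent\emph{Lower bound in \eqref{main-1}.} Let $\lambda<b<\lambda+\ve(N^\chi)$, so that $u_b(o)<N^{-\chi}$. On the event $\{m(h)<N^\alpha\}$, \eqref{growth} gives
\[
S_{u_b}\le CN^{-\chi}(S_h)^\zeta\le CN^{\zeta(1+\alpha)-\chi},
\]
which tends to $0$. Proposition \ref{prop-branching}(ii) and \eqref{tail} then yield $b-\lambda\le(1+bN^{-a})(\lambda_N-\lambda)$.

\noindent\emph{Upper bound in \eqref{main-2}.} Let $n=N^{1/\chi}$ and $b=\lambda(D_n)+Mn^\zeta/N$, where $M$ is a constant. Then $b\to\lambda$. By Lemma \ref{lem-u} below, some $x\in D_n$ has $u_b(x)\ge Mn^\zeta/(bN)$. Hence $Nu_b(o)\ge cM$ by \eqref{growth}. For $M$ large, Proposition \ref{prop-branching}(i) gives $\lambda_N\le\lambda(D_n)+MN^{\zeta/\chi-1}$.

\noindent\emph{Lower bound in \eqref{main-2}.} Apply Proposition \ref{prop-box} with $n=N^\chi$. Since $\chi-1>\alpha$, \eqref{tail} gives $\lambda(D_n)-\lambda\le(1+CN^{-a}\log N)(\lambda_N-\lambda)$.
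\end{proof}

Section \ref{sec-walk} deals with one particle and proves Proposition \ref{prop-growth}. Section \ref{sec-log} computes the drift of $\log S_f$. Proposition \ref{prop-rightmost} is proved in Section \ref{sec-rightmost}, and Propositions \ref{prop-branching} and \ref{prop-box} in Section \ref{sec-flux}. Section \ref{sec-ex} treats the examples.

\section{Estimates for the driving walk}\label{sec-walk}

Call $f:\Lambda\to(0,\infty)$ \emph{$A$-tame} if $f(y)\le Af(x)$ for all neighbors $x,y$ and $\max_Kf\le A\inf_\Lambda f$.

\begin{lemma}\label{lem-tame}
There is $A_0$ such that every positive $f$ with $Qf\le0$ is $A_0$-tame. Also, $\varphi_D(y)\le A_0\varphi_D(x)$ for neighbors $x,y\in D$.
\end{lemma}
\begin{proof}
If $f\ge0$ and $Qf(x)\le0$, then $q(x,y)f(y)\le\bar qf(x)$. This gives the bounds between neighbors. The walk hits $K$ almost surely before being absorbed, so optional stopping gives $\inf f\ge\min_Kf$. Finally, $K$ is finite and connected.
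\end{proof}

\begin{lemma}\label{lem-h}
A ground state exists and is $A_0$-tame. Each $x\notin K$ has a neighbor $y$ with $h(y)\le(1-\lambda/\bar q)h(x)$. Consequently:
\begin{enumerate}
\item[\rm (i)] for large $n$, the set $D_n$ is connected, has diameter $O(\log n)$ for its own graph distance, and lies between the balls of radii $c\log n$ and $C\log n$ around $o$;
\item[\rm (ii)] every $A$-tame $f$ satisfies $f\le Cf(o)h^{C}$, where $C$ depends only on $A$ and the walk.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem-tame} and a diagonal argument, $\varphi_D/\varphi_D(o)$ has a positive limit along some sequence of balls. The limit solves $Qh=-\lambda h$, so it is tame and $\inf h>0$. For $x\notin K$, the equation says that a weighted average of $h$ over the neighbors of $x$ is at most $(1-\lambda/\bar q)h(x)$. Since $h\ge1$, every $x$ is thus joined to $K$ by a path of length at most $C\log h(x)$ along which $h$ decreases. This and the tameness of $h$ give (i) and (ii).
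\end{proof}

\begin{lemma}\label{lem-u}
For $b>\lambda$, the function $u_b$ is positive, $A_0$-tame and nondecreasing in $b$, and it solves
\begin{equation}\label{kpp}
Qu_b+bu_b(1-u_b)=0 .
\end{equation}
If $b>\lambda(D)$, then $\max_Du_b\ge1-\lambda(D)/b$.
\end{lemma}
\begin{proof}
The probability of survival up to time $t$ solves $\partial_tu=Qu+bu(1-u)$ with $u=1$ at time $0$, and it decreases to $u_b$. So $u_b$ solves \eqref{kpp}. By the comparison principle, $u_b$ dominates every $v:\Lambda\to[0,1]$ such that $Qv+bv(1-v)\ge0$. This applies to $v=u_{b'}$ for $b'<b$, and to $v=(1-\lambda(D)/b)\,\varphi_D/\max\varphi_D$. Taking $D\ni x$ large shows that $u_b(x)>0$. Tameness follows from $Qu_b\le0$.
\end{proof}

For a gapped walk, fix a finite $F\supset K$ and $b_*>\lambda$ such that $g_b(x):=E_xe^{b\tau_F}$ is finite for $b\le b_*$. Then $g_b\ge1$, $g_b=1$ on $F$, and $Qg_b=-bg_b$ off $F$. As in Lemma \ref{lem-tame}, the $g_b$ are tame, with a constant that is uniform in $b\in[\lambda,b_*]$.

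\begin{lemma}\label{lem-gap}
Let the walk be gapped and let $b\in(\lambda,b_*]$. Then $u_b\le Cu_b(o)g_b$ and $h\le Cg_b$, with $C$ uniform in $b$. For each $\eta>0$ we have $g_b\le Ch^{1+\eta}$, uniformly over $b$ close enough to $\lambda$.
\end{lemma}
\begin{proof}
Let $f\ge0$ be bounded, with $Qf\ge-bf$. Stop the submartingale $e^{bt}f(X_t)$ at $\tau_F\wedge t$. Since $e^{bt}P_x(\tau_F>t)\to0$, we get $f\le(\max_Ff)\,g_b$. Apply this to $u_b$, and to $\varphi_D$ for $\lambda(D)\le b$, and pass to the limit in $D$. This gives the first two bounds.

Stopping $e^{\lambda t}h(X_t)$ at $\tau_F$ gives $g_\lambda\le h$. For $b=(1-r)\lambda+rb_*$, H\"older's inequality and Lemma \ref{lem-h}(ii) give $g_b\le g_\lambda^{1-r}g_{b_*}^r\le Ch^{1+Cr}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-growth}]
For a general walk, use Lemmas \ref{lem-h}(ii) and \ref{lem-u}. For a gapped walk, use Lemma \ref{lem-gap}.

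Now let the walk be critical at infinity. Fix $\eta\in(0,1)$, and let $t$ and $y=y(x)$ be as in \eqref{crit} for $x$ outside a finite set $F$. Then
\begin{equation}\label{updown}
e^{\lambda t}p_t(x,y)\ge2\Big(\frac{h(x)}{h(y)}\Big)^{1-\eta},\qquad
e^{\lambda t}p_t(y,x)\ge2\Big(\frac{h(y)}{h(x)}\Big)^{1+\eta}.
\end{equation}
Since $\hat p_t\le1$, we have $h(y)\le h(x)/2$. The first inequality in \eqref{updown} bounds $h(x)/h(y)$ from above, and the second then bounds $p_t(y,x)$ away from zero, uniformly in $x$. The rates are bounded, so there is $R$ such that the paths with at most $R$ jumps carry at least $3/4$ of $p_t(y,x)$. In particular, $x$ and $y$ are within distance $R$.

Choose $s\in(0,\lambda)$ with $e^{(\lambda-s)t}\le3/2$. Write $u=u_b$ and $\delta=(1-s/\lambda)A_0^{-R}$. If $u(x)\le\delta$, then $b(1-u)\ge s$ along every path that ends at $x$ and has at most $R$ jumps. The Feynman-Kac formula for \eqref{kpp} then gives $u(y)\ge\frac34e^{st}p_t(y,x)u(x)$. With \eqref{updown},
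\begin{equation}\label{step}
u(x)\le\delta\quad\Longrightarrow\quad u(y)h(y)^{-1-\eta}\ge u(x)h(x)^{-1-\eta}.
\end{equation}

Let $x_0=x$ and $x_{j+1}=y(x_j)$, until a point $x_J\in F$ is reached. Note that $u(x_J)\le Cu(o)$. If $u(x_j)\le\delta$ for all $j$, iterating \eqref{step} gives \eqref{growth} with $\zeta=1+\eta$. Otherwise let $j$ be the last index with $u(x_j)>\delta$. If $j=J$, then $u(o)\ge c$. If $j<J$, then $u(x_{j+1})\ge\delta A_0^{-R}$, and iterating from $x_{j+1}$ gives $u(o)\ge c\,h(x)^{-1-\eta}$. In both cases \eqref{growth} follows from $u(x)\le1$.
\end{proof}

We also need a function that decays under $P_t$ strictly more slowly than $h$.

\begin{lemma}\label{lem-psi}
There are $\theta\in(0,1)$, $s<\lambda$ and a function $\psi$ such that
\[
c\,h^\theta\le\psi\le Ch^\theta,\qquad Q\psi\ge-s\psi-C .
\]
If the walk is critical at infinity, every $\theta\in(0,1)$ is allowed.
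\end{lemma}
\begin{proof}
Off $K$ we have $Qh^\theta\ge-\bar q(1-A_0^{-\theta})h^\theta$. So $\psi=h^\theta$ works for small $\theta$.

In the critical case take $\eta=1-\theta$, and $t,s$ as in the previous proof. By \eqref{updown}, $e^{st}P_th^\theta\ge h^\theta$ outside a finite set. Put $\psi=\int_0^te^{sr}P_rh^\theta\,dr$. We have $e^{-\bar qr}h^\theta\le P_rh^\theta\le h^\theta$, so $\psi$ is comparable to $h^\theta$. Since $h^\theta$ is tame, $Q$ is a bounded operator on the functions dominated by a multiple of $h^\theta$. Therefore $Q\psi+s\psi=e^{st}P_th^\theta-h^\theta$, which is nonnegative outside a finite set.
\end{proof}

\section{The logarithm of an empirical average}\label{sec-log}

Fix a positive function $f$ and a configuration $\xi$. Put
\[
p_i=f(\xi(i))/S_f,\qquad \sigma_f=\sum_ip_i^2\in[1/N,1].
\]
Each transition $e$ of the system has a rate $r_e$, and we attach to it a number $\rho_e=\rho_e(f)$.
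\begin{itemize}
\item Particle $i$ steps from $x$ to $y$. Then $r_e=q(x,y)$ and $\rho_e=1+p_i\big(f(y)/f(x)-1\big)$.
\item Particle $i$ is absorbed and restarts from particle $j\ne i$. Then $r_e=\kappa(\xi(i))/(N-1)$ and $\rho_e=(1-1/N)(1-p_i+p_j)$.
\end{itemize}
Thus $\rho_e$ is the factor by which $S_f$ changes, multiplied by $1-1/N$ at an absorption. The average of $(1-1/N)(1-p_i+p_j)$ over $j\ne i$ is $1-p_i$. Summing over the transitions of particle $i$ therefore gives
\begin{equation}\label{mean}
\sum_{e\text{ of }i}r_e(\rho_e-1)=p_i\,\frac{Qf(\xi(i))}{f(\xi(i))}.
\end{equation}
Define the \emph{noise} $\cN_f=\sum_er_e(\rho_e-1-\log\rho_e)\ge0$. Absorptions occur at total rate $Nm(\kappa)$, so \eqref{mean} gives
\begin{equation}\label{identity}
\cL\log S_f=\iota_N\,m(\kappa)+\frac{m(Qf)}{m(f)}-\cN_f .
\end{equation}
The total jump rate is at most $N\bar q$. Hence, if $\Pi_N$ is an invariant probability measure and $\log S_f$ is integrable,
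\begin{equation}\label{stationary}
\lambda_N=\int\Big(\cN_f-\frac{m(Qf)}{m(f)}\Big)\,d\Pi_N .
\end{equation}

\begin{lemma}\label{lem-noise}
Let $f$ be $A$-tame and $N\ge2A$. Let $I$ be the set of particles located where $Qf\le-\frac\lambda2f$. With constants depending only on $A$ and the walk,
\[
|\log\rho_e|\le C,\qquad \cN_f+\sum_er_e\log^2\rho_e\le C\sigma_f,\qquad \cN_f\ge c\sum_{i\in I}p_i^2 .
\]
\end{lemma}
\begin{proof}
For a step, $\rho_e\in[1/A,A]$ and $|\rho_e-1|\le Ap_i$. A particle that can be absorbed lies in $K$, so it has $p_i\le A/N\le1/2$. For an absorption we thus have $\rho_e\in[1/4,2]$ and $|\rho_e-1|\le p_j+(A+2)/N$. It follows that $\rho_e-1-\log\rho_e$ and $\log^2\rho_e$ are both comparable to $(\rho_e-1)^2$.

For each $j$, the restarts from $j$ have total rate at most $2\bar q$. So
\[
\sum_er_e(\rho_e-1)^2\le C(\sigma_f+1/N)\le 2C\sigma_f .
\]
For $i\in I$, \eqref{mean} and the Cauchy-Schwarz inequality give $\sum_{e\text{ of }i}r_e(\rho_e-1)^2\ge\lambda^2p_i^2/(4\bar q)$.
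\end{proof}

\section{Bounds for the farthest Fleming-Viot particles}\label{sec-rightmost}

We use a form of Foster's criterion that keeps track of the noise. For a function $G$ on $\Lambda^N$, let $\nabla_eG$ be its increment under the transition $e$.

\begin{lemma}\label{lem-foster}
Let $G$ have finite sublevel sets, let $\sigma\ge0$ be a bounded function, and let $A\ge1$ and $c_1>0$. Suppose that $|\nabla_eG|\le A$ and $\sum_er_e(\nabla_eG)^2\le A\sigma$ everywhere, and that
\[
\cL G\le-c_1-\sigma/A\qquad\text{on }\{G\ge G_0\}.
\]
Then the system is ergodic and, with $\beta=1/(3A^2)$,
\begin{equation}\label{foster}
\int\big(e^{\beta(G-G_0)^+}-1\big)\,d\Pi_N\ \le\ \frac2{c_1}\int\sigma\,\ind_{\{G<G_0+1/\beta\}}\,d\Pi_N .
\end{equation}
\end{lemma}
\begin{proof}
Put $g=(G-G_0)^+$ and $V=e^{\beta g}-1-\beta g\ge0$. Since $\beta A\le1$, Taylor's formula gives
\[
\cL V\le-\beta(e^{\beta g}-1)(c_1+\sigma/A)+\tfrac32\beta^2e^{\beta g}A\sigma .
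\]
If $g\ge1/\beta$, then $e^{\beta g}-1\ge e^{\beta g}/2$, and the terms in $\sigma$ have a nonpositive sum. If $g<1/\beta$, the last term is at most $2\beta\sigma$. Hence
\[
\cL V\le-\beta c_1(e^{\beta g}-1)+2\beta\sigma\ind_{\{g<1/\beta\}}.
\]
The system is irreducible and has bounded rates, so it is positive recurrent by Foster's criterion. Apply Dynkin's formula to $V$ on $[0,t]$, divide by $t$, and let $t\to\infty$. Fatou's lemma gives \eqref{foster}.
\end{proof}

We apply the lemma to functions $G=\sum_ka_k\log m(f_k)$ with $\sum_ka_k=0$. The term $m(\kappa)$ in \eqref{identity}, over which we have no pointwise control, then cancels:
\begin{equation}\label{homog}
\cL G=\sum_ka_k\Big(\frac{m(Qf_k)}{m(f_k)}-\cN_{f_k}\Big),\qquad \nabla_eG=\sum_ka_k\log\rho_e(f_k).
\end{equation}
One of the $f_k$ will be $u=u_{b_1}$, for a fixed $b_1$ slightly above $\lambda$. By Lemma \ref{lem-u},
\begin{equation}\label{corrector}
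c\le u\le1,\qquad Qu\ge-b_1u,\qquad \sigma_u\le C/N,
\end{equation}
where $c$ and $C$ depend on $b_1$.

\begin{proof}[Proof of Proposition \ref{prop-rightmost}]
\emph{General walks, and walks critical at infinity.} Take $\theta,s,\psi$ from Lemma \ref{lem-psi}. The function $\psi$ is tame. The map $r\mapsto\log S_{h^r}$ is convex, so $\sigma_{h^r}=S_{h^{2r}}/(S_{h^r})^2$ is nondecreasing in $r\ge0$. Therefore $\sigma_\psi\le C\sigma_{h^\theta}\le C\sigma_h$. By Lemma \ref{lem-noise}, $\cN_h\ge c_2\sigma_h$ for some $c_2>0$, and $\cN_\psi\le C\sigma_h$. Choose $\delta\in(0,1]$ such that $\delta\cN_\psi\le c_2\sigma_h/2$. Put $b_1=\lambda+\delta(\lambda-s)/2$ and
\[
G=(1+\delta)\log m(h)-\delta\log m(\psi)-\log m(u).
\]
Since $c\le\psi\le Ch$,
\begin{equation}\label{Gh}
\log m(h)-C\le G\le2\log m(h)+C .
\end{equation}
In particular $G$ has finite sublevel sets. By \eqref{homog}, \eqref{corrector} and Lemma \ref{lem-noise}, we have $|\nabla_eG|\le C$, $\sum_er_e(\nabla_eG)^2\le C\sigma_h$, and
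\[
\cL G\le-\frac{\delta(\lambda-s)}2+\frac C{m(\psi)}+\frac CN-\frac{c_2}2\sigma_h .
\]
So there is a constant $M$ such that, for large $N$, the drift condition of Lemma \ref{lem-foster} holds with $\sigma=\sigma_h$ whenever $m(\psi)\ge M$. If $m(\psi)<M$, then $S_h\le(S_{h^\theta})^{1/\theta}\le CN^{1/\theta}$. By \eqref{Gh}, we may thus take
\[
G_0=2(1/\theta-1)\log N+C,
\]
with $A$ and $c_1$ independent of $N$.

The system is therefore ergodic, and $\log S_h$ is integrable by \eqref{foster}. Formula \eqref{stationary} with $f=h$ now gives
\begin{equation}\label{noise-h}
\lambda_N-\lambda=\int\cN_h\,d\Pi_N\ \ge\ c_2\int\sigma_h\,d\Pi_N\ \ge\ c_2/N .
\end{equation}
For $\alpha>2(1/\theta-1)$, Markov's inequality with \eqref{foster}, \eqref{Gh} and \eqref{noise-h} yields
\[
\Pi_N\big(m(h)\ge N^\alpha\big)\le CN^{-\beta(\alpha-2(1/\theta-1))}(\lambda_N-\lambda).
\]
This is \eqref{tail}. If the walk is critical at infinity, $\theta$ can be taken close to $1$, and so every $\alpha>0$ is allowed.

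\emph{Gapped walks.} Ergodicity and \eqref{noise-h} have just been proved. Let $b\in(\lambda,b_*]$, $b_1=(\lambda+b)/2$ and
\[
G=\log m(g_b)-\log m(u),\qquad \sigma=\sigma_{g_b}+\sigma_u .
\]
The functions $g_b$ and $u$ are tame, with a constant independent of $b$. We have $Qg_b\le-bg_b+C$. The particles in $F$ contribute at most $1/N$ to $\sigma_{g_b}$, so Lemma \ref{lem-noise} gives $\cN_{g_b}\ge c_3(\sigma_{g_b}-1/N)$, with $c_3$ independent of $b$. By \eqref{homog} and \eqref{corrector},
\[
\cL G\le-\frac{b-\lambda}2+\frac C{m(g_b)}+\frac CN-c_3\sigma ,
\]
where $C$ may depend on $b$. Also $\log m(g_b)\le G\le\log m(g_b)+C$. So Lemma \ref{lem-foster} applies for large $N$, with $G_0$ and $c_1$ independent of $N$, and with $A$ and $\beta$ independent of both $N$ and $b$.

Given $\alpha>0$, put $\eta=\alpha\beta/4$, and fix $b$ such that $c\,h\le g_b\le Ch^{1+\eta}$ (Lemma \ref{lem-gap}). On $\{G<G_0+1/\beta\}$, every particle has $h\le CN$, hence $g_b\le CN^\eta h$. On this event we thus have $\sigma\le CN^{2\eta}\sigma_h$. Since $G\ge\log m(h)-C$, \eqref{foster} and \eqref{noise-h} give
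\[
\Pi_N\big(m(h)\ge N^\alpha\big)\le CN^{-\alpha\beta+2\eta}(\lambda_N-\lambda)=CN^{-\alpha\beta/2}(\lambda_N-\lambda).\qedhere
\]
\end{proof}

\section{The flux of Fleming-Viot}\label{sec-flux}

\begin{proof}[Proof of Proposition \ref{prop-branching}]
Write $u=u_b$. It is bounded above and away from zero, so \eqref{stationary} applies. By \eqref{kpp}, $m(Qu)/m(u)=-b+b\,m(u^2)/m(u)$, and $m(u^2)/m(u)=S_u\sigma_u$. Hence
\begin{equation}\label{balance}
\lambda_N-b=\int\big(\cN_u-b\,S_u\,\sigma_u\big)\,d\Pi_N .
\end{equation}
Since $u$ is $A_0$-tame, the constants of Lemma \ref{lem-noise} do not depend on $b$.

(i) We have $\cN_u\le C\sigma_u$ and $S_u\ge Nu(o)/A_0$. So the integrand in \eqref{balance} is nonpositive as soon as $Nu(o)\ge CA_0/\lambda$.

(ii) If $S_u\le1/2$, then $Qu\le-\frac\lambda2u$ at every occupied site, and so $\cN_u\ge c'\sigma_u$ for some $c'>0$. The integrand is therefore nonnegative when $S_u\le\min\{1/2,c'/(\lambda+1)\}$. It is always at least $-b$, because $S_u\sigma_u=m(u^2)/m(u)\le1$.
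\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-box}]
Put $D=D_n$. Let $f=\varphi_D$ on $D$ and $f=\min_D\varphi_D$ elsewhere. By Lemmas \ref{lem-tame} and \ref{lem-h}(i), the oscillation of $\log f$, and hence that of $\log S_f$, is at most $C\log n$.

Run the stationary system $(\xi_t)$, and let $T$ be the first time at which some particle has $h>n/A_0$. Before $T$, all occupied sites and their neighbors lie in $D$. There \eqref{identity} gives $\cL\log S_f\le\iota_Nm(\kappa)-\lambda(D)$. By Dynkin's formula,
\[
E\big[\log S_f(\xi_{T\wedge1})-\log S_f(\xi_0)\big]\le\lambda_N-\lambda(D)P(T>1).
\]
By stationarity we may replace $\xi_0$ with $\xi_1$ on the left, so the left side is at least $-C(\log n)P(T\le1)$. Since $\lambda(D)\le\lambda(K)$, we obtain
\[
\lambda_N\ge\lambda(D)-C(\log n)P(T\le1).
\]
Given $T\le1$, the particle with $h>n/A_0$ stays in place until time $1$ with probability at least $e^{-\bar q}$. Hence $P(T\le1)\le e^{\bar q}\,\Pi_N\big(m(h)\ge n/(A_0N)\big)$.
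\end{proof}

\section{Computing the correction}\label{sec-ex}

\begin{proof}[Proof of Proposition \ref{prop-line}]
If $\lambda<b<-\Psi(\gamma)$, then $Qe^{\gamma\cdot}\le-be^{\gamma\cdot}$ outside a finite set $F$. So $E_xe^{b\tau_F}\le e^{\gamma x}$, and the walk is gapped.

Suppose that $\lambda\ge-\Psi(\gamma)$. Let $H$ be a limit point of $h(x+\cdot)/h(x)$ as $x\to\infty$. Then $H(z)e^{-\gamma z}$ is positive and superharmonic for the walk on $\Z$ with rates $q_\infty(z)e^{\gamma z}$. That walk is centered, hence recurrent, so the function is constant. It follows that $\lambda=-\Psi(\gamma)$ and that $h(x+1)/h(x)\to e^\gamma$.

For fixed $t$ and $j$, the quantities $\hat p_t(x,x-j)$ and $\hat p_t(x-j,x)$ thus converge to transition probabilities of the centered walk. For $t=j^2$, these limits are at least $c/j$ by the local limit theorem. Since $c/j>2e^{-\eta\gamma j}$ for large $j$, \eqref{crit} holds with $y=x-j$.
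\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-ex}]
In (a)--(c) the drift makes absorption certain. Write $\lambda_\infty=q_++q_--2w>0$ and $\lambda[L]=\lambda(\{1,\dots,L\})$. We use the standard fact that a positive $f$ with $Qf\le-Ef$ on $D$ forces $\lambda(D)\ge E$.

In the cases (a) with $\omega\le1$, and (b), we show that $\lambda=\lambda_\infty$ and that $\lambda[L]-\lambda$ is regularly varying in $L$. Proposition \ref{prop-line} and \eqref{main-2}, with $\chi\downarrow1$, then give
\begin{equation}\label{cutoff}
\lambda_N-\lambda\ \sim\ \lambda\big[\lfloor\gamma^{-1}\log N\rfloor\big]-\lambda .
\end{equation}

\emph{Case (a), $\omega\le1$.} The Perron vector on $\{1,\dots,L\}$ is $e^{\gamma x}\sin(k_L(L+1-x))$, and $\lambda[L]=\lambda_\infty+2w(1-\cos k_L)$. Here $k_L\in(0,\pi/L)$ is fixed by the equation at site $1$, which reads
\[
\sin(k_L(L+1))=\omega\sin(k_LL).
\]
If $\omega=1$, then $k_L=\pi/(2L+1)$. If $\omega<1$, then $\sin k_L\cot(k_LL)\to\omega-1<0$, so $k_LL\to\pi$. We conclude by \eqref{cutoff}.

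\emph{Case (a), $\omega=e^k>1$.} Note that $k<\gamma$. For large $L$ the same formulas hold with $\sinh$ and $\cosh$, and $k-k_L$ is of order $e^{-2kL}$. So $\lambda=\lambda_\infty-2w(\cosh k-1)\in(0,\lambda_\infty)$, the walk is gapped, $h(x)=e^{(\gamma-k)(x-1)}$, and $\lambda[L]-\lambda$ is of order $e^{-2kL}$. The lower bound in \eqref{main-2} gives $\lambda_N-\lambda\ge N^{-2k/(\gamma-k)-o(1)}$. Proposition \ref{prop-rightmost} gives $\lambda_N-\lambda\ge c/N$.

For the upper bound, the probability measure $\nu(x)\propto e^{-(\gamma+k)x}$ satisfies $\nu Q=-\lambda\nu$. Integrating \eqref{kpp} against it gives
\[
(b-\lambda)\,\nu(u_b)=b\,\nu(u_b^2).
\]
Let $1<r<\min\{2,(\gamma+k)/(\gamma-k)\}$. Apply \eqref{growth} with $\zeta$ so close to $1$ that $\nu(h^{r\zeta})<\infty$. Then $\nu(u_b^2)\le\nu(u_b^r)\le Cu_b(o)^r$, while $\nu(u_b)\ge c\,u_b(o)$. So $b-\lambda\le Cu_b(o)^{r-1}$ for $b$ near $\lambda$. Hence $\ve(n)\le Cn^{1-r}$, and \eqref{main-1} concludes.

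\emph{Case (b).} The function $e^{\gamma x}$ gives $\lambda[L]\ge\lambda_\infty+(1-e^{-\gamma})v(L)$. For the converse, fix $\eta\in(0,1)$ and restrict $Q$ to the integers of $[(1-\eta)L,L]$. This matrix is similar to the symmetric one with diagonal entries $-q_+-d_x$ and off-diagonal entries $\sqrt{q_+d_{x+1}}$. Comparing it entrywise with a matrix with constant coefficients, we get
\[
\lambda[L]\le q_++q_-+v\big(\lfloor(1-\eta)L\rfloor\big)-2\sqrt{q_+(q_-+v(L))}+O\big((\eta L)^{-2}\big).
\]
Since $L^{-2}=o(v(L))$ and $\eta$ is arbitrary, $\lambda[L]-\lambda_\infty\sim(1-e^{-\gamma})v(L)$. We conclude by \eqref{cutoff}.

\emph{Case (c).} Call $x$ good if $d_x=q_-$. Let $\ell$ be the length of the longest run of good sites in $\{1,\dots,L\}$. Almost surely $\ell\sim\log L/\log(1/p)$ \cite{ER}. Restricting $Q$ to this run gives $\lambda[L]\le\lambda_\infty+2w\big(1-\cos\frac\pi{\ell+1}\big)$.

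For the lower bound, declare $0$ and $L+1$ bad, and let $k=\pi/(\ell+1+M)$ for a constant $M$. Between consecutive bad sites $y<z$, put
\[
f(x)=e^{\gamma x}\,\frac{\cos\big(k(x-\frac{y+z}2)\big)}{\cos\big(k\frac{z-y}2\big)},\qquad y\le x\le z .
\]
The ratio of cosines equals $1$ at bad sites, and it is at most $1+k\cot(kM/2)\le1+2/M$ at their neighbors. At good sites, $Qf\le-\big(\lambda_\infty+2w(1-\cos k)\big)f$. At bad sites,
\[
Qf\le-\big(\lambda_\infty+(q'-q_-)(1-e^{-\gamma})-C/M\big)f .
\]
Fix $M$ large. For large $L$ we get $\lambda[L]\ge\lambda_\infty+2w(1-\cos k)$. So $\lambda=\lambda_\infty$ and $\lambda[L]-\lambda\sim\pi^2w(\log p)^2/\log^2L$. This equivalent is the same for all $L$ between $c\log N$ and $C\log N$. The general form of \eqref{main-2} and Lemma \ref{lem-h}(i) give the result.

\emph{Case (d).} Here $Qf=W^{-1}(\Delta-\mu)(Wf)$. The rates are elliptic because $W$ is positive and $\Delta W\le\mu W$. Absorption is certain because $\int_0^\infty p_t(x,o)\,dt=W(o)$. Moreover, $\lambda(D)-\mu$ is the first Dirichlet eigenvalue of $-\Delta$ on $D$, so $\lambda=\mu$.

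The function $hW$ is positive and harmonic on $\Z^d$, hence constant. So $\hat p_t$ is the kernel of the simple random walk. By Lemma \ref{lem-h}, every distant $x$ has a point $y$ within distance $j$ such that $h(y)\le e^{-cj}h(x)$, while $\hat p_{j^2}(x,y)\ge cj^{-d}$. Taking $j$ large shows that the walk is critical at infinity.

The function $\log h$ is subadditive and Lipschitz, and it grows linearly. So it is asymptotic to the norm in the statement, and $D_n$ lies between $(1-\eta)(\log n)U$ and $(1+\eta)(\log n)U$ for each $\eta>0$ and large $n$. The first Dirichlet eigenvalue of the discrete Laplacian on $rU\cap\Z^d$ is asymptotic to $\Lambda_1(U)/r^2$, since $U$ is convex. We conclude by \eqref{main-2} with $\chi\downarrow1$.
\end{proof}

\end{document}
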